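\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Positive representations with $m/(d+1)$ atoms]{Positive Representations with $m/(d+1)$ Atoms in All Large Dimensions}
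\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any $m$ measurements of a nonnegative measure on a $d$-dimensional domain are reproduced by at most $m$ Dirac masses. Counting unknowns suggests that $m/(d+1)$ should suffice. We prove that this count is asymptotically attained in every fixed dimension $d\geq d_0$, for the low-frequency measurements of any continuous positive density on any closed manifold, and for polynomial moments on the ball and the simplex. The constant is optimal for generic densities.
\end{abstract}

Let $\mu$ be a nonnegative measure on a compact $d$-dimensional domain $\Omega$, and let $E$ be an $m$-dimensional space of continuous functions which contains the constants. The truncated moment problem reads
\begin{equation}\label{eq:P}
\mbox{find $\nu\geq 0$ such that}\quad \int_\Omega f\,d\nu=\int_\Omega f\,d\mu\quad\mbox{for all $f\in E$.}\tag{$\mathcal P$}
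\end{equation}
Its solutions are also those of total variation minimization under the same constraints. The finitely supported ones are the \emph{positive cubature formulas} for $\mu$.

Representer theorems~\cite{BCD,Duval}, like Tchakaloff's theorem~\cite{Tch}, give a solution with at most $m$ atoms. For trigonometric moments on the circle, about $m/2$ atoms are enough. Duval~\cite[Sec.~4]{Duval} explains this gap informally by the fact that an atom has two \emph{degrees of freedom}, its mass and its position. In dimension $d$ an atom has $d+1$ of them, which predicts $m/(d+1)$ atoms.

We prove this prediction in all but finitely many dimensions.

\section{Related works and main theorem}

\subsection{Counting atoms.}
The value $m/(d+1)$ has been the benchmark of numerical cubature since McLaren~\cite{McL}, and computed rules often come close to it (see, e.g., \cite{XG}). By the Alexander--Hirschowitz theorem~\cite{AH}, it is the number of \emph{complex} atoms needed for generic polynomial moments. Twice the generic number always suffices if real weights of both signs are allowed~\cite{BT}. Positivity changes the problem: in high dimension, some moment vectors require nearly $m$ atoms~\cite{DK}.

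Improvements of Tchakaloff's bound for positive weights are known on curves and in the plane~\cite{RS}. On the two-sphere, Cheng and Yu~\cite{CY} reach $(13/32+o(1))m$ atoms. For equal weights, the order $O_d(m)$ was obtained on spheres by Bondarenko, Radchenko and Viazovska~\cite{BRV}, then on manifolds~\cite{GG} and for doubling weights~\cite{DF}. Xu and Xu~\cite{XX} obtain the constant $4/(\pi\sqrt3)$ on the two-sphere. None of these results gives the constant $1/(d+1)$ in a dimension $d\geq2$.

\subsection{Main theorem.}
Let $\Omega$ be a closed connected Riemannian manifold of dimension $d$, and let $G$ be a finite group of isometries, possibly trivial. We denote by $E_\lambda$ the space of real $G$-invariant combinations of Laplace eigenfunctions with eigenvalue at most $(2\pi\lambda)^2$. If $\omega_d$ is the volume of the unit ball, Weyl's law~\cite{Don} gives
\[
m_\lambda:=\dim E_\lambda\sim \omega_d\vol(\Omega)\lambda^d/|G|.
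\]
Let $N_\lambda(\mu)$ be the least number of atoms of a solution to~\eqref{eq:P} with $E=E_\lambda$.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ such that the following holds for every $d\geq d_0$. Let $\mu=w\vol$ be a doubling measure on $\Omega$, where $w$ is continuous, $G$-invariant and positive almost everywhere. Then
\begin{equation}\label{eq:main}
\limsup_{\lambda\to\infty}\frac{N_\lambda(\mu)}{m_\lambda}\leq\frac1{d+1}.
\end{equation}
For $w$ in a residual subset of the continuous positive invariant densities, the limit exists and equals $1/(d+1)$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\geq d_0$. Every continuous positive density on the sphere $\mathbb S^d$, the $d$-dimensional ball or the $d$-dimensional simplex has positive cubature formulas of degree $t$ with at most $(1+o(1))m/(d+1)$ nodes as $t\to\infty$, where $m$ is the dimension of the space of polynomials of degree at most $t$. The same holds on the torus $\mathbb T^d$ for the frequencies $|k|\leq t$.
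\end{corollary}

\begin{remark}
The dimension is fixed in these statements: there is no error term in $d$. We do not compute $d_0$, and the dimensions below $d_0$ are not covered.
\end{remark}

\begin{remark}
The proof reduces the problem to a periodic one in $\RR^d$, which is solved by stacking lattices of dimension $d-1$. The reduction follows the scheme of~\cite{BRV,XX}: a nearly exact configuration, a sampling inequality proved with a maximal function, then a small displacement. Stacks of sliding layers appear in~\cite{ZST}. Our zero estimate adapts the argument of Shidlovskii's lemma~\cite{Shi} and of the Grauert--M\"ulich theorem~\cite{OSS}. The lattices are obtained by deforming a random one, an idea due to Klartag~\cite{Kla}.
\end{remark}

\section{Proof of the main result}

\subsection{Reminder on band-limited functions.}
We write $\ee(s)=e^{2\pi is}$, and we call \emph{spectrum} the support of the Fourier transform. The dual of a lattice $\Gamma$ is $\Gamma^*$. A set is \emph{periodic} if it is a finite union of cosets of a lattice of full rank.

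\begin{definition}
A periodic set $X\subset\RR^d$ is a \emph{model of radius $a$} if
\begin{itemize}
\item[(M1)] the Fourier transform of $\dens(X)^{-1}\sum_{x\in X}\delta_x$ equals $\delta_0$ near the ball $\{|\xi|\leq a\}$;
\item[(M2)] no nonzero smooth function of polynomial growth with spectrum in that ball vanishes on $X$ together with its gradient.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:bloch}
If $X$ is $\Gamma$-periodic, it is enough to check \emph{(M2)} for exponential sums whose frequencies lie in a single coset of $\Gamma^*$.
\end{lemma}

\begin{proof}
Let $F$ be as in (M2). Multiplying $\widehat F$ by a smooth $\Gamma^*$-periodic function replaces $F$ with a rapidly convergent combination of its $\Gamma$-translates. By a partition of unity, we may thus assume that $F=\sum_\xi\ee(\xi\cdot x)g_\xi(x)$, where $\xi$ runs over the points of one coset in the ball and the $g_\xi$ have spectrum in a tiny neighborhood of $0$. By Poisson summation, the vanishing conditions read $H(\eta)(\widehat g_\xi(\eta))_\xi=0$ for a smooth matrix $H$. The assumption says that $H(0)$ is injective. So $H$ has a smooth left inverse near $0$, and $F=0$.
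\end{proof}

\subsection{From a model to the manifold.}
\begin{proposition}\label{prop:transfer}
Assume that for every $\eps>0$ there is a model in $\RR^d$ of some radius $a$ and of density at most $(1+\eps)\omega_da^d/(d+1)$. Then~\eqref{eq:main} holds in dimension $d$.
\end{proposition}

\begin{proof}
We first take $G$ trivial. Fix a small $\eps$ and rescale the model $X$ so that $a=(1+\eps)^2$. Cover $\Omega$, up to a null set, with finitely many disjoint charts in which lengths are Euclidean up to a factor $1+\eps$.

\emph{Maximal function.} Let $\psi\in C_c^\infty(\RR)$ equal $1$ on $[0,1]$ and vanish beyond $(1+\eps)^2$. The kernel $K_\lambda$ of $\psi(-\Delta/(2\pi\lambda)^2)$ reproduces $E_\lambda$. By the semiclassical functional calculus~\cite[Th.~14.9]{Zwo},
\begin{equation}\label{eq:kernel}
|\nabla_x^jK_\lambda(x,y)|\leq C_{j,N}\lambda^{d+j}(1+\lambda\dist(x,y))^{-N}.
\end{equation}
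Moreover, in a chart, $K_\lambda$ magnified by $\lambda$ around $x$ converges, locally uniformly in all variables, to a convolution kernel $k_x$ with Fourier transform $\psi(|\xi|_x^2)$. The spectrum of $k_x$ lies in $\{|\xi|\leq a\}$.

Fix $N$ larger than the doubling exponent of $\mu$. For $f\in E_\lambda$, set
\[
f^*(x)=\sup_y\frac{|f(y)|}{(1+\lambda\dist(x,y))^{N}},\qquad \|f\|=\int f^*d\mu .
\]
By~\eqref{eq:kernel}, $|\nabla^jf|\leq C\lambda^jf^*$ for $j\leq2$. Hence $|f(y)|$ is at most the $\mu$-average of $|f|$ on $B(y,\delta/\lambda)$ plus $C\delta f^*(y)$. Taking $\delta$ small to absorb the last term, and using doubling, we get
\[
f^*(x)\leq C\int\frac{|f(z)|\,d\mu(z)}{(1+\lambda\dist(x,z))^{N}\,\mu(B(z,1/\lambda))}.
\]
Integrating in $x$ gives
\begin{equation}\label{eq:max}
\|f\|\leq C\int|f|\,d\mu .
\end{equation}

\emph{An approximate solution.} Let $h\in(0,1)$. Let $\chi:\Omega\to[0,1]$ be continuous, with compact support in the union of the charts and in $\{w>0\}$. In each chart, give the point $y\in\lambda^{-1}X$ the weight $\lambda^{-d}\tilde\chi(y)/\dens(X)$, where $\tilde\chi$ is the density of $\chi\mu$ in coordinates. This defines a measure $\nu_1$. Next, partition $\Omega$ into cells of diameter at most $h/\lambda$ and volume at least $c(h/\lambda)^d$, and move the $(1-\chi)\mu$-mass of each cell to one of its points. This defines $\nu_2$.

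For a given $h$, we choose $\chi$ so that the closure of $\{\chi<1\}$ has such a small volume that $\nu_2$ has at most $\eps\lambda^d$ atoms for large $\lambda$. Then $\nu=\nu_1+\nu_2=\sum_ic_i\delta_{x_i}$ has at most $(1+O(\eps))m_\lambda/(d+1)$ atoms. Set
\[
S(f)=\sum_ic_i\big(|f(x_i)|+\lambda^{-1}|\nabla f(x_i)|\big).
\]
We claim that for $h$ small and $\lambda$ large, with $C$ \emph{independent of $h$ and $\chi$},
\begin{equation}\label{eq:three}
\sum_ic_if^*(x_i)\leq C\|f\|,\qquad \Big|\int f\,d(\nu-\mu)\Big|\leq Ch\|f\|,\qquad \|f\|\leq CS(f).
\end{equation}
Below, $o(1)$ refers to $\lambda\to\infty$ with $h$ and $\chi$ fixed. We use that $\tilde\chi$ is uniformly continuous and that $w$ is bounded below near $\supp\chi$.

The first inequality holds because $f^*$ varies by a bounded factor on balls of radius $1/\lambda$.

In the second one, $\nu_2-(1-\chi)\mu$ contributes at most $Ch\|f\|$. The rest equals $\int fe_\lambda\,d\vol$, where $e_\lambda(z)=\int K_\lambda(y,z)\,d(\nu_1-\chi\mu)(y)$. By (M1), each $k_x$ is integrated exactly by every translate of $X$. So $e_\lambda\to0$ uniformly, by~\eqref{eq:kernel} and dominated convergence. Away from $\supp\chi$ we have $e_\lambda=O(\lambda^{-\infty})$, while $\sup|f|\leq C\lambda^N\|f\|$. Hence this part is $o(1)\|f\|$.

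For the third one, (M2) and a normal family argument give, for each $\delta>0$, a number $T$ such that
\[
|F(0)|\leq T\sum_{y\in X-p,\ |y|<T}\big(|F(y)|+|\nabla F(y)|\big)+\delta
\]
for all $p$ and all $F$ with spectrum in the ball and $|F(y)|\leq(1+2|y|)^N$. Every limit of the functions $f(x+\cdot/\lambda)/f^*(x)$ is such an $F$, since it is reproduced by some $k_x$. Thus these functions satisfy the same inequality, with $2\delta$, for $x\in\supp\chi$ and $\lambda$ large. Integrating in $x$,
\[
\int|f|\chi\,d\mu\leq C_\delta S(f)+(2\delta+o(1))\|f\|.
\]
Also $\int|f|(1-\chi)d\mu\leq S(f)+Ch\|f\|$. With~\eqref{eq:max}, small $\delta$ and $h$ give the claim.

\emph{Correction.} For $p=(\alpha_i,v_i)_i$, with norm $\max_i\max(|\alpha_i|,|v_i|)$, define $\Theta(p)\in E_\lambda^*$ by
\[
\Theta(p)f=\sum_ic_i(1+\alpha_i)f\big(\exp_{x_i}(v_i/\lambda)\big).
\]
By duality, the third inequality in~\eqref{eq:three} says that every functional of norm $1$ has a preimage of norm at most $C$ under $D\Theta(0)$. By the first one, $\Theta-D\Theta(0)$ is $C'r$-Lipschitz on the ball of radius $r<1$. Fix $r<1$ with $CC'r\leq1/2$. Correcting the residual through $D\Theta(0)$ then halves it at each step. The iteration stays in that ball and converges to a solution of $\Theta(p)=\mu$ as soon as $\|\Theta(0)-\mu\|\leq r/(2C)$. By the second inequality, this holds for $h$ small. The new weights are positive, and the number of atoms has not increased.

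If $G$ is not trivial, we choose the charts in a fundamental domain and transport them by $G$, along with $\chi$ and $\nu_1$. For invariant $f$, the estimates~\eqref{eq:three} are unchanged when each orbit of $\nu_1$ is merged into one atom. We then correct on the invariant space.
\end{proof}

\subsection{A zero estimate.}
From now on $n=d-1$. For a finite set $S\subset\RR^n$, let
\[
\rho(S)=\dim\operatorname{Aff}(S)+2,\qquad \rho(\emptyset)=0.
\]
This is the rank of the vectors $(1,\xi)$, $\xi\in S$, plus $\mathbf 1_{S\neq\emptyset}$, so $\rho$ is monotone and submodular.

Let $\Xi\subset\RR^n$ have $R$ elements, and fix integers $r_\xi$ and $n_\xi\geq1$ for $\xi\in\Xi$. Let $z_1,\dots,z_P\in\CC\setminus\{0\}$ be distinct, and let $L_1,\dots,L_P$ be lattices of $\RR^n$. For $s=(s_1,\dots,s_P)\in(\RR^n)^P$ and $j\geq0$, consider the vectors $f=(f_\xi)$, where $f_\xi=z^{r_\xi}p_\xi(z)$ and $p_\xi$ is a polynomial of degree less than $n_\xi+j$. Let $\mathcal N_j(s)$ be the space of those which satisfy
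\begin{equation}\label{eq:cond}
\sum_{\xi\in\Xi\cap Q}\ee(\xi\cdot s_k)f_\xi(z_k)\,(1,\xi)=0,\qquad \sum_{\xi\in\Xi\cap Q}\ee(\xi\cdot s_k)f'_\xi(z_k)=0
\end{equation}
for every $k$ and every coset $Q$ of $L_k$.

\begin{lemma}\label{lem:zero}
Assume that $\sum_k\sum_Q\rho(S\cap Q)\geq\sum_{\xi\in S}(n_\xi+2R)$ for all $S\subseteq\Xi$. Then $\mathcal N_0(s)=\{0\}$ for $s$ in a dense open set.
\end{lemma}

\begin{proof}
The condition is open. Suppose that it fails on an open set. Let $\mathcal F_j(s)$ be the span of $\mathcal N_j(s)$ over the field $\CC(z)$. By semicontinuity, the dimensions of $\mathcal N_j$ and $\mathcal F_j$, $j\leq2R$, are constant on some open box $O$ in that set. The spaces $\mathcal F_0\subseteq\mathcal F_2\subseteq\dots\subseteq\mathcal F_{2R}$ are nonzero subspaces of $\CC(z)^\Xi$, so $\mathcal F_j=\mathcal F_{j+2}$ on $O$ for some $j\leq2R-2$.

If $s,s'\in O$ differ only in $s_k$, then $(z-z_k)^2\mathcal N_j(s')\subseteq\mathcal N_{j+2}(s)$. Hence $\mathcal F_j(s')=\mathcal F_j(s)$, and \emph{$\mathcal F_j$ is constant on $O$}. Adding the same small vector $b$ to every $s_k$ acts on the solutions by the diagonal matrix $(\ee(-\xi\cdot b))_\xi$, whose entries are distinct for a suitable $b$. An invariant subspace of such a matrix is a coordinate subspace. Thus $\mathcal F_j=\CC(z)^S$ for some $S\neq\emptyset$.

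Take $|S|$ elements of $\mathcal N_j(s)$ which form a basis of $\mathcal F_j$. Their determinant is a nonzero Laurent polynomial with fewer than $\sum_S(n_\xi+2R)$ roots in $\CC\setminus\{0\}$. For each coset $Q$ of $L_k$ which meets $S$, the conditions~\eqref{eq:cond} give $\rho(S\cap Q)-1$ independent constant combinations of the rows which vanish at $z_k$, one of them to second order. Different cosets involve different rows. So the determinant vanishes at $z_k$ to order at least $\sum_Q\rho(S\cap Q)$, a contradiction.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}.}
Let $B$ be the open unit ball of $\RR^n$. The function $c(\xi)=2\sqrt{1-|\xi|^2}$, extended by $0$, is the length of the chord of the $d$-dimensional ball above $\xi$. Let $\gamma$ be the probability measure $c\,d\xi/\omega_d$. The following result is proved in Section~\ref{sec:lattice}.

\begin{proposition}\label{prop:rank}
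For large $n$, there is a lattice $\Lambda\subset\RR^n$ of covolume $v\leq\omega_nn^{-1.55}$, with $\Lambda\cap B=\{0\}$, such that every rotation-invariant Borel set $\cA\subseteq B$ satisfies
\begin{equation}\label{eq:rank}
\EE\,\rho\big(\cA\cap(\theta+\Lambda)\big)\geq(n+2)\gamma(\cA),
\end{equation}
where $\theta$ is uniform in $\RR^n/\Lambda$.
\end{proposition}

Set $\sigma=\omega_d/((d+1)v)$. Since $\omega_d/\omega_n$ is of order $n^{-1/2}$, we have $\sigma>1$ for large $n$.

\emph{A weight on the frequencies.} Call a measurable function $\ell\geq0$, vanishing outside $B$, \emph{admissible} if $\sum_S\ell\leq\rho(S)$ for every finite subset $S$ of almost every coset of $\Lambda$. These functions form a weakly compact convex subset of $L^2(B)$. One of them has a rotational average at least $c/\sigma$.

Indeed, otherwise the Hahn--Banach theorem gives a radial $\phi\geq0$ such that $\int\phi\ell<\int\phi c/\sigma$ for all admissible $\ell$. In each coset, order the points of $B$ by decreasing $\phi$, and let $\ell$ be the successive increments of $\rho$. This is Edmonds' greedy choice~\cite{Edm}, which is admissible by submodularity. By~\eqref{eq:rank},
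\[
\int\phi\ell=v\int_0^\infty\EE\,\rho\big(\{\phi>r\}\cap(\theta+\Lambda)\big)\,dr\geq(d+1)v\int\phi\,d\gamma=\int\phi c/\sigma,
\]
a contradiction.

\emph{Finitely many lattices.} Fix $a<1$ and let $c_a(\xi)=2\sqrt{a^2-|\xi|^2}$. Convolve $\ell$ with a narrow radial probability density. Since $\rho$ is translation invariant, the result satisfies the inequalities on every coset. It is continuous, and its rotational average exceeds $c_a/\sigma$ on $\{|\xi|\leq a\}$. Approximate that average by the mean over finitely many rotations. Then replace each rotation with a nearby map of determinant one which is rational in a basis of $\Lambda$.

We obtain commensurable lattices $L_1,\dots,L_J$ of covolume $v$, with no nonzero point in $\{|\xi|\leq a\}$, nonnegative functions $\ell_j$, and $\eta>0$, such that
\begin{equation}\label{eq:loads}
\sum_S\ell_j\leq\rho(S)\ \mbox{ for $S$ in a coset of $L_j$},\qquad \frac\sigma J\sum_j\ell_j\geq c_a+\eta\ \mbox{ on $\{|\xi|\leq a\}$}.
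\end{equation}

\emph{The stack.} Let $P$ be a large multiple of $J$. Extend $(L_k)$ with period $J$, take shifts $(s_k)$ with period $P$, and set
\[
X=\bigcup_{k\in\ZZ}(s_k+L_k^*)\times\{k/\sigma\}.
\]
Its density is $\sigma v=\omega_d/(d+1)$. In $\{|\xi|\leq a\}$, each layer has the Fourier transform of $v$ times the Lebesgue measure of its hyperplane. Since $\sigma>1$, (M1) follows.

The set $X$ is periodic under $\Gamma=(\bigcap_jL_j^*)\times(P/\sigma)\ZZ$. Consider an exponential sum as in Lemma~\ref{lem:bloch}. Its horizontal frequencies form a set $\Xi$ whose size $R$ is bounded independently of $P$ and of the coset. Above $\xi\in\Xi$ there are $n_\xi\leq c_a(\xi)P/\sigma+1$ consecutive vertical frequencies. Up to a unimodular factor, the sum is $\sum_\xi\ee(\xi\cdot x)f_\xi(z)$ at the point $(x,y)$, with $z=\ee(\sigma y/P)$. Its vanishing to second order on $X$ is exactly~\eqref{eq:cond} with $z_k=\ee(k/P)$.

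By~\eqref{eq:loads}, $\sum_k\sum_Q\rho(S\cap Q)\geq(P/\sigma)\sum_S(c_a+\eta)$. So Lemma~\ref{lem:zero} applies once $P\eta/\sigma\geq2R+1$. Up to translation, which does not affect the vanishing conditions, only finitely many frequency sets occur. Hence one choice of shifts works for all of them, and $X$ is a model of radius $a$. Since $a<1$ is arbitrary, Proposition~\ref{prop:transfer} gives~\eqref{eq:main}. The last assertion of the theorem is proved in Section~\ref{sec:generic}.\qed

\subsection{Proof of Corollary~\ref{cor:main}.}
The sphere and the torus are direct cases of Theorem~\ref{thm:main}. The ball is the image of $\mathbb S^d$ under the projection which forgets $x_{d+1}$, and its Lebesgue measure is the image of a multiple of $|x_{d+1}|\vol$. The simplex is the image of $\mathbb S^d$ under $x\mapsto(x_i^2)_i$, with the measure $\prod_i|x_i|\vol$. Both measures are doubling. Polynomials of degree $t$ lift to the spherical polynomials of degree $t$, resp.\ $2t$, which are invariant under $x_{d+1}\mapsto-x_{d+1}$, resp.\ under all sign changes. We apply the theorem with these groups.\qed

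\section{Lattices whose cosets are all rich}\label{sec:lattice}

\subsection{The lattice.}
Let $V=n^{1.55}$ and $t(y)=n\log|y|$. Let $\Psi$ be the standard Gaussian distribution function. A finite set is \emph{$\eps$-normal} if, for every unit vector $b$, the distribution function of $\sqrt n\ip yb$ over that set is uniformly within $\eps$ of $\Psi$. An affine hyperplane contains at most a fraction $2\eps$ of such a set.

\begin{theorem}\label{thm:lattice}
Let $0<\eps<10^{-12}$. For $n$ large enough, there is a lattice $\Lambda\subset\RR^n$ of covolume $v\in[\omega_n/(2V),\omega_n/V]$ with the following properties.
\begin{enumerate}
\item[(i)] $\Lambda\cap B=\{0\}$, and $\Lambda$ contains an $\eps$-normal set of at most $V$ unit vectors, no two of them opposite.
\item[(ii)] If $\dist(\theta,\Lambda)\geq10/\sqrt n$, then $\theta+\Lambda$ contains an $\eps$-normal set, at least half of which forms a set $Y$ with $|Y|\geq V/100$, $-4\leq t\leq-1$ on $Y$, and
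\[
|\ip y{y'}|\leq n^{-0.45}\ \ (y\neq y'),\qquad\sum_{y,y'\in Y}\ip y{y'}^2\leq2|Y|^2/n.
\]
\item[(iii)] Let $\cD=\{t\leq-n^{0.35}\}$. On each sphere centered at $0$ and contained in $\cD$, at least half of the points $y$ satisfy $(y+\Lambda)\cap\cD=\{y\}$.
\end{enumerate}
\end{theorem}

The proof is given in Appendix~\ref{app}. Thus $\Lambda$ is a dense packing lattice whose nonzero cosets all meet $B$ in many well-spread points.

\subsection{Proof of Proposition~\ref{prop:rank}.}
In this proof the constants do not depend on $\eps$, which is chosen last. We identify rotation-invariant sets with sets of values of $t$. The density of $\gamma$ in that variable is comparable to $e^t\min(|t|,n)^{1/2}$.

Write $\theta=\theta_0+\zeta$, where $\theta_0$ is uniform and $\zeta$ is independent and uniform on the sphere of radius $s/\sqrt n$, with $1/10\leq s\leq2n^{0.175}$. We say that $\theta_0$ is \emph{far} if (ii) applies to it, which has probability $1-o(1)$. For far $\theta_0$ and $y\in Y$, let $z_y=n\ip y\zeta/(s|y|)$. In the range $-s^2-5\leq t(y+\zeta)\leq0$, we have $z_y=O(n^{0.175})$ and
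\[
t(y+\zeta)=t(y)+s^2/2+sz_y+O(n^{-0.3}),
\]
with derivative $s(1+o(1))$ in $z_y$. The two-dimensional marginals of the sphere and the bound $|\ip y{y'}|\leq n^{-0.45}$ then give:
\begin{itemize}
\item[$(*)$] in that range, the densities of $t(y+\zeta)$ and of the pairs $(t(y+\zeta),t(y'+\zeta))$ are $1+o(1)$ times those of independent Gaussian variables with means $t(y)+s^2/2$, $t(y')+s^2/2$ and variance $s^2$.
\end{itemize}

\emph{Small sets.} If $\cA\cap\cD$ carries half of $\gamma(\cA)$, then by (iii) the left-hand side of~\eqref{eq:rank} is at least $\vol(\cA\cap\cD)/v\geq cVn^{-1/2}\gamma(\cA)$, which suffices.

Otherwise, one of the pieces $\cA_j=\cA\cap\{-j^2\leq t<-(j-1)^2\}$, $1\leq j\leq n^{0.175}+1$, has $\gamma(\cA_j)\geq cn^{-0.175}\gamma(\cA)$. Take $s=\sqrt2j$. On this piece the Gaussian densities in $(*)$ are comparable to $e^t/j$. So each $y+\zeta$ falls in $\cA_j$ with a probability comparable to
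\[
q=j^{-1}\int_{\cA_j}e^tdt\geq cn^{-0.525}\gamma(\cA),
\]
and each pair with probability $O(q^2)$. Let $H$ be the Gram matrix of the $y$ which do so. From $(\tr H)^2\leq\operatorname{rank}H\cdot\tr H^2$, the Cauchy--Schwarz inequality and (ii),
\[
\EE_\zeta\operatorname{rank}H\geq c\,\frac{(q|Y|)^2}{q|Y|+q^2|Y|^2/n}\geq c'\min\big(n^{1.025}\gamma(\cA),n\big).
\]
This rank is at most $\rho(\cA\cap(\theta+\Lambda))$. Hence~\eqref{eq:rank} holds if $\gamma(\cA)\leq c_1$, for an absolute constant $c_1>0$.

\emph{Large sets.} Let $\cC=B\setminus\cA$. Say that $\theta$ \emph{fails} if $\cA\cap(\theta+\Lambda)$ lies in a hyperplane. It is enough to show that this has probability at most $\gamma(\cC)$. Take $s=1/10$.

If $\theta_0$ is far, normality shows that for \emph{every} $\zeta$, at least $98\%$ of the points of $Y$ have $|z_y|\leq3$, hence $t(y+\zeta)\in[-5,-1/2]$. If $\theta$ fails, at least half of $Y+\zeta$ therefore lies in $\cC\cap[-5,-1/2]$. Counting pairs with $(*)$, this has probability at most $C\gamma(\cC)^2$.

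If $\theta_0$ is not far, we may take $0<|\theta|\leq11/\sqrt n$. The unit vectors $x$ of (i) with $\sqrt n\ip x\theta\leq-6|\theta|$ satisfy $x+\theta\in B$, and they form a fraction at least $\Psi(-6)-\eps$. If $\theta$ fails, two of them, $x$ and $x'$, have $x+\theta,x'+\theta\in\cC$. Since $|\ip x{x'}|\leq1/2$, the map $\theta\mapsto(|x+\theta|,|x'+\theta|)$ is bi-Lipschitz near $0$ on each plane parallel to $x$ and $x'$. Let $l$ be the Lebesgue measure of the radii of $\cC$ in $[1/2,1]$. This case has probability at most
\[
CV^2v^{-1}\omega_{n-2}(11/\sqrt n)^{n-2}\,l^2,\qquad\mbox{whereas}\qquad\gamma(\cC)\geq c2^{-n}l^{3/2}.
\]
For large $n$, the former is at most $\gamma(\cC)/2$. Hence~\eqref{eq:rank} holds if $\gamma(\cC)\leq c_2$, for an absolute constant $c_2>0$.

\emph{Intermediate sets.} Assume $\gamma(\cA)\geq c_1$ and $\gamma(\cC)\geq c_2$. Take a constant $s\geq1$ such that $\gamma(t<-s^2)\leq c_1/2$. By $(*)$ and Chebyshev's inequality, with probability $1-o(1)$, a fraction at least $c_3>0$ of $Y+\zeta$ lies in $\cA$. If $4\eps<c_3$, these points are in no hyperplane. The left-hand side of~\eqref{eq:rank} is then $(1-o(1))(n+2)\geq(n+2)(1-c_2)$.\qed

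\section{Is it optimal?}

\subsection{Generic densities.}\label{sec:generic}
Fix $\lambda$. The moment vectors of the measures with $N<m_\lambda/(d+1)$ atoms form the smooth image of a manifold of dimension $N(d+1)<m_\lambda$. This is a countable union of compact sets with empty interior. The linear map from invariant continuous functions $w$ to the moments of $w\vol$ is onto $E_\lambda^*$, hence open. So the densities with $N_\lambda<m_\lambda/(d+1)$ form a meager set. There are countably many spaces $E_\lambda$, so a residual set of densities has $N_\lambda\geq m_\lambda/(d+1)$ for all $\lambda$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Special measures.}
The lower bound does not hold for every density. For the Lebesgue measure of $\mathbb T^d$, the finite subgroup annihilated by a lattice $L\subset\ZZ^d$ is an exact formula as soon as $L$ has no nonzero point of norm at most $\lambda$. Klartag's packings~\cite{Kla}, rounded to integer lattices, thus give $O(m_\lambda/d^2)$ atoms. We claim no lower bound for other symmetric cases, such as the uniform measure of the sphere.

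\section{Conclusion}
In every large dimension, the number of atoms needed to reproduce the low frequencies of a generic positive density is asymptotically the number of measurements divided by the number of parameters of an atom. This is $d+1$ times less than the bound of the representer theorem. The dimension enters only through the existence of a lattice satisfying~\eqref{eq:rank}, with $\Lambda\cap B=\{0\}$ and $\sigma\geq1$. The conclusion therefore holds in any dimension where such a lattice is found. Our argument uses the freedom of the weights, and it does not apply to equal-weight formulas.

\appendix
\section{Proof of Theorem~\ref{thm:lattice}}\label{app}

We apply a Gaussian deformation to a random lattice, and then push its short vectors out of the ball in one step. Gaussian concentration shows that this can be done without emptying any other coset.

\subsection{Notation and quoted results.}
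Here $\eps$ is fixed and $n\to\infty$. We write $\tO(b)$ for $O(b\log^Cn)$, with constants depending on $\eps$. Matrices carry the Hilbert--Schmidt product and its norm $\|\cdot\|$. For $y\neq0$, let
\[
u_y=y/|y|,\qquad\hat y=u_y\otimes u_y-I/n,\qquad\mbox{so that}\quad\ip{\hat y}{\hat y'}=\ip{u_y}{u_{y'}}^2-1/n.
\]
A set has \emph{Gram bound} $K$ if $\sum_y\ip E{\hat y}^2\leq K\|E\|^2$ for all $E$. Equivalently, $\|\sum_yc_y\hat y\|^2\leq K\sum_yc_y^2$. Two points are \emph{close} if $|\ip{u_y}{u_{y'}}|>n^{-1/2}\log n$, and \emph{aligned} if $|\ip{u_y}{u_{y'}}|>0.95$.

A \emph{random lattice} is Haar distributed with covolume $\omega_n/V$. The \emph{mass} of a set is its volume divided by that covolume, so the mass has density $Ve^t$ in the variable $t$. We use two results on random lattices.

\smallskip
\textbf{(R)} (Rogers~\cite{Ro55}, \cite[Th.~4]{Ro56}; see also~\cite[Sec.~1]{GSV}.) Let $k^2\leq n$. Let $F(x_1,\dots,x_k)$ be even in each variable and vanish unless all $x_i$ lie in a symmetric set of mass $U$. The expectation of the sum of $F$ over $k$-tuples of nonzero pairs $\pm x$ of the lattice differs from that for the Poisson process of pairs with the same intensity by at most
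\[
C^{k^2}(3/4)^{n/2}(U+1)^k\sup|F|.
\]
Indeed, linearly independent tuples contribute exactly as for the Poisson process, and Rogers' bound on the $k$-th moment of the counting function bounds the expected number of dependent tuples of distinct pairs.

\smallskip
\textbf{(S)} (Ordentlich, Regev and Weiss~\cite[Th.~1.1]{ORW}.) Let $n>25$ and $\eta,\delta\in(0,1)$. If a convex body has mass $U\geq2^{66}(\eta\delta)^{-6.5}n^3$, then with probability at least $1-\delta$, every coset of the lattice meets it in $(1\pm\eta)U$ points.

\subsection{Emptying the ball.}
Let $\varphi\geq0$ be $1$-Lipschitz, supported in $[-5\log n,1]$, and equal to $1-t$ on $[-2\log n,1]$. Let $J=[-\frac12\log n-1,-\frac12\log n]$ and $\alpha=\varphi-\mathbf 1_J$. For a lattice $\Lambda_1$, we count each pair $\pm x$ once, we call \emph{contacts} the pairs with $t(x)\in J$, and we set
\[
A=\sum_x\alpha(t(x))\,\hat x .
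\]

\begin{lemma}\label{lem:push}
With probability $1-o(1)$, a random lattice $\Lambda_1$ has the following properties.
\begin{enumerate}
\item[(a)] No pair has $t\leq-2\log n$. There are $O(V)$ pairs with $t\leq2$. They have Gram bound $n^{0.01}$ and satisfy $\|\sum u_x\otimes u_x\|_\op\leq n^{0.56}$. There are at most $n^{1.05}$ contacts, and $\|A\|_\op\leq n^{0.3}$.
\item[(b)] There is a traceless $A'$ with $\|A'\|_\op=o(1)$ such that $h=(I+2(A+A')/n)^{1/2}$ maps the contacts to unit vectors, and $h\Lambda_1\cap B=\{0\}$.
\item[(c)] The lattice $h\Lambda_1$ satisfies \emph{(iii)}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The counts follow from (R) with $k\leq2$. For the Poisson process, the matrix Bernstein inequality~\cite{Tro} bounds every fixed $L^p$ norm of the operator norms of
\[
\sum_{t\leq2}\hat x\otimes\hat x,\qquad\sum_{t\leq2}u_x\otimes u_x,\qquad\sum_{t\in J}u_x\otimes u_x,\qquad A
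\]
by $\tO(1)$, $\tO(n^{0.55})$, $\tO(n^{0.05})$ and $\tO(n^{0.275})$ respectively. Apply (R) to the traces of their $1000$-th powers, then Markov's inequality. This proves (a), and bounds the third norm by $n^{0.06}$.

(b) By (R), with high probability no two contacts are close. Moreover, the Gram matrix of their $\hat x$ is $I+o(1)$ in operator norm. Indeed, let $H$ be its off-diagonal part and $M=n^{1.05}$. The closed walks through two, three and four distinct points contribute $O(M^2n^{-4})$, $O(M^3n^{-4})$ and $O(M^4n^{-6})$ to $\EE\tr H^4$.

Write $\ip A{\hat x}=(1-1/n)\alpha(t(x))+F(x)$, where $F(x)$ is the contribution of the other pairs. For the Poisson process, $F(x)$ is a compound Poisson sum of $O(V)$ centered terms which are subexponential at scale $n^{-1}\log n$. By Bernstein's inequality, its $L^k$ norm is at most $Cn^{-1}(\sqrt{kV}+k)\log n$. Applying (R) to $\sum_xF(x)^{1000}$, we get $|F|\leq n^{-0.2}$ on all contacts with high probability.

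Now take an even $k\sim n^{0.35}$ and $U=V\exp(2n^{0.3})$. The expected number of pairs with $t\leq2n^{0.3}$ and $|F|>1/4$ is at most
\[
Ue^{-k}+(C\log n)^kC^{(k+1)^2}(3/4)^{n/2}(U+1)^{k+1}=o(1).
\]

We look for $A'=\sum c_x\hat x$, a sum over the contacts, such that $|hx|=1$ for each of them. Since $\alpha(t)=-t$ on $J$, this is a linear system $\ip{A'}{\hat x}=O(n^{-0.2})$. Its solution has $\ell^2$ norm $O(n^{0.325})$. The rows of $H$ have $\ell^2$ norm $\tO(n^{-0.475})$, so $\max|c_x|=\tO(n^{-0.15})$ and $\|A'\|_\op=\tO(n^{-0.09})$. Consequently, uniformly in $y\neq0$,
\begin{equation}\label{eq:h}
t(hy)=t(y)+\ip A{\hat y}+o(1).
\end{equation}
For a pair which is not a contact, $t+\alpha(t)\geq1$. So $t(hx)\geq1/2$ if $t(x)\leq2n^{0.3}$. For the remaining pairs, $t(hx)>0$ because $\|A\|_\op\leq n^{0.3}$.

(c) Let $r_0$ be the radius of $\cD$, $r_1=r_0+1/n$ and $\kappa=1-2n^{-0.7}$, so that $|hx|\geq\kappa|x|$. Let $\pi_r(l)$ be the fraction of the sphere of radius $r$ which lies within $r_1$ of a given point of norm $l$. For $r\leq r_1$, it decreases in $l$. By Siegel's formula, $\EE\sum_{x\neq0}\pi_r(\kappa|x|)=V(r_1/\kappa)^n\leq\exp(-n^{0.35}/2)$, the sum being over all nonzero vectors. So with high probability this sum is less than $1/2$ for every positive multiple $r\leq r_1$ of $1/n$. Rounding up the radius of the sphere gives (iii).
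\end{proof}

\subsection{Equidistribution of the cosets.}
Let $k\geq4$ be such that a law whose first $k$ moments are close enough to the Gaussian ones is within $\eps/8$ of $\Psi$. Let $\tau^2=C_1\log n$, where $C_1$ is a large constant depending on $k$. The \emph{window} is the shell $0.48\tau^2\leq t\leq0.52\tau^2$.

\begin{lemma}\label{lem:smooth}
With probability $1-o(1)$, a random lattice $L$ has minimum distance at least $0.99$, covering radius at most $2$, and the following property. Each coset $\theta+L$ has a subset $Y_\theta$ in the window such that:
\begin{enumerate}
\item[(a)] no two points of $Y_\theta$ are aligned, and $Y_0$ contains one vector of each pair of $L$ in the window;
\item[(b)] any given vector is close to at most $n^{10}$ points of $Y_\theta$;
\item[(c)] if $p>0$ and $|p'|\leq2p$, then for every monomial $Q$ of degree at most $k$,
\[
\Big|\sum_{y\in Y_\theta}p(t(y))Q(u_y)-M_p\int_{\mathbb S^{n-1}}Q\Big|\leq n^{-k-1}M_p,\qquad M_p=\frac V2\int_{0.48\tau^2}^{0.52\tau^2}p(t)e^tdt,
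\]
where the sphere carries its uniform probability measure.
\end{enumerate}
\end{lemma}

\begin{proof}
The minimum distance is given by Siegel's formula. Apply (S) to a ball of mass $n^{10}/4$, with $\eta=1/2$ and $\delta=1/n$. This bounds the covering radius. It also gives (b), since the points of the window which are close to a given vector lie in two balls of radius less than $1$.

By polarization, each monomial of degree $j\leq k$ is a bounded combination of the functions $\ip yb^j$, for $b$ in a set of polynomial size. Let $K=K(k)$ be large. Apply (S), with $\eta=\delta=n^{-K^2}$, to the balls whose radii lie on a grid of mesh $n^{-K}$ in the window. Apply it also to their intersections with the half-spaces $\{\pm\ip yb\leq l\}$, for $l\geq0$ on such a grid. There are $n^{O(K)}$ bodies, and their masses are large enough if $C_1$ is large. Take differences and Riemann sums. On each shell of width about $n^{-k-3}$ in $t$, the sum of $Q(u_y)$ over any coset then equals the corresponding integral, up to $n^{-k-3}$ times the mass of the shell.

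If two points $y,y'$ of a coset in the window are aligned, then $y+y'$ is the only vector of $2\theta+L$ of length less than $1/3$. So the aligned pairs are disjoint. Keep one point of each such pair at random, and each other point with probability $1/2$. By Chebyshev's inequality, some outcome halves all the shell sums to the same precision. This gives (a) and (c).
\end{proof}

We record three consequences of (c), writing $p_y=p(t(y))$:
\begin{equation}\label{eq:design}
\Big\|\sum_yp_y\hat y\Big\|=O(M_pn^{-4}),\qquad\Big\|\sum_yp_y\,\hat y\otimes\hat y\Big\|_\op=O(M_pn^{-2}),
\end{equation}
and, for each unit vector $b$, the law of $\sqrt n\ip{u_y}b$ under the weights $p_y$ is within $\eps/8$ of $\Psi$.

\subsection{The Gaussian deformation.}
Let $W$ be an isotropic centered Gaussian vector in the space of traceless symmetric matrices, scaled so that $\ip W{\hat y}$ has variance $\tau^2$. Let $g=g_W$ be the multiple of $(I+2W/n)^{1/2}$ with determinant one, and set
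\[
T_W(y)=t(y)+\tau^2/2+\ip W{\hat y}.
\]
We say that $W$ is \emph{regular} if
\begin{itemize}
\item $\|W\|_\op\leq2\tau\sqrt n$ and $\big|\|W\|^2/n^2-\tau^2/2\big|\leq n^{-1/2}$;
\item the lattice $gL$ satisfies the conclusions of Lemma~\ref{lem:push};
\item every nonzero $x\in L$ with $t(gx)\leq2$ lies in the window.
\end{itemize}
The first condition holds with probability $1-o(1)$. It gives $\|g-I\|_\op=\tO(n^{-1/2})$ and $\log\det(I+2W/n)=-\tau^2+\tO(n^{-1/2})$. Hence, in the window,
\begin{equation}\label{eq:proxy}
t(gy)=T_W(y)+\tO(n^{-1/2})\quad\mbox{whenever $t(gy)$ or $T_W(y)$ is $\tO(1)$.}
\end{equation}

If $L$ is random, then $gL$ is a random lattice independent of $W$. So the second condition also has probability $1-o(1)$. For each of the $O(V)$ vectors $x'\in gL$ with $t(x')\leq2$, a Taylor expansion gives
\[
t(g^{-1}x')=t(x')-\tau^2/2-\ip W{\hat x'}+2|Wu_{x'}|^2/n+o(1).
\]
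This lies in the window except with probability $n^{-10}$, because $2|Wu_{x'}|^2/n$ concentrates at $\tau^2$. From now on \emph{we fix $L$ as in Lemma~\ref{lem:smooth} such that $W$ is regular with probability at least $0.9$}.

For regular $W$, the set $\{x\in Y_0:t(gx)\leq2\}$ has Gram bound $K_0=O(n^{0.01})$. Indeed, for traceless $E$ and $E'=g^{-1}Eg^{-1}$,
\[
\ip E{\hat x}=|gu_x|^2\big(\ip{E'}{\widehat{gx}}+\tr E'/n\big),\qquad|\tr E'|=\tO(\|E\|).
\]
Let $A_W=\sum_{x\in Y_0}\varphi(T_W(x))\hat x$.

\begin{lemma}\label{lem:lip}
Let $W,W'$ be regular with $\|W-W'\|=\tO(\sqrt n)$. The matrix $A$ of the lattice $g_WL$ satisfies $\|A-A_{W'}\|=\tO(n^{0.56})$.
\end{lemma}

\begin{proof}
The matrix $A$ is the traceless part of $S=\sum\alpha(t(gx))u_{gx}\otimes u_{gx}$, and $\|S\|_\op=\tO(n^{0.56})$. Since $\|g-I\|=\tO(1)$, replacing $S$ with $g^{-1}Sg^{-1}$ costs $\tO(n^{0.56})$. The traceless part becomes $\sum\alpha(t(gx))|gu_x|^{-2}\hat x$, where $|gu_x|=1+\tO(1/n)$. Replacing $\alpha$ with $\varphi$ costs $O(\sqrt{K_0n^{1.05}})$. Passing to $A_W$ with~\eqref{eq:proxy} costs $\tO(\sqrt{K_0V/n})$. Finally, the coefficients of $A_W-A_{W'}$ are bounded by $|\ip{W-W'}{\hat x}|$ and are supported in a union of two sets with Gram bound $K_0$. So $\|A_W-A_{W'}\|\leq2K_0\|W-W'\|$.
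\end{proof}

\subsection{A single coset.}
We consider two cases:
\[
\mbox{(I)}\ \ \dist(\theta,L)\geq9.5/\sqrt n,\ \ \mathcal I=[-3,-2];\qquad\qquad\mbox{(II)}\ \ \theta=0,\ \ \mathcal I=J.
\]
Set $M=\frac V2\int_{\mathcal I}e^tdt$, which is of order $n^{1.55}$, resp.\ $n^{1.05}$. Let $Y(W)=\{y\in Y_\theta:T_W(y)\in\mathcal I\}$.

In case (I), a point $y\in Y_\theta$ is aligned with at most one $x\in Y_0$, its \emph{partner}. Then $x=\pm(y-\theta_*)$, where $\theta_*$ is the only vector of $\theta+L$ of length less than $1/3$. Let $F_y$ be the sum $\ip{A_W}{\hat y}$ with the partner's term removed.

\begin{lemma}\label{lem:coset}
In both cases, for each unit vector $b$, with probability at least $1/2$, $W$ is regular and:
\begin{enumerate}
\item[(a)] $|Y(W)|=(1+o(1))M$; only $o(M)$ points of $Y_\theta$ have $T_W$ within $1/\log n$ of an endpoint of $\mathcal I$; and the law of $\sqrt n\ip{u_y}b$ on $Y(W)$ is within $\eps/2$ of $\Psi$;
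\item[(b)] $Y(W)$ has no close pair, and it has Gram bound $K=\tO(1+Mn^{-5/4})$;
\item[(c)] in case \emph{(I)}, $\sum_{y\in Y(W)}F_y^2\leq Mn^{-0.4}$.
\end{enumerate}
All the estimates are uniform in $\theta$ and $b$.
\end{lemma}

\begin{proof}
Call $y\in Y_\theta\cup Y_0$ \emph{active} if $T_W(y)\in[-5\log n,1]$. This forces the standard Gaussian $Z_y=\ip W{\hat y}/\tau$ into $[-1.03\tau,-0.97\tau]$. Let $f\geq0$ be supported in $[-5\log n,1]$. Then $p_y=\EE f(T_W(y))$ is a weight as in Lemma~\ref{lem:smooth}(c), and $M_p=(1+o(1))\frac V2\int fe^tdt$.

The correlation of $Z_y$ and $Z_{y'}$ is $r_{yy'}=\ip{\hat y}{\hat y'}/(1-1/n)$. For at most eight points, no two of them close, these correlations are $\tO(1/n)$. Expanding the Gaussian density gives
\begin{equation}\label{eq:product}
\EE\prod_if_i(T_W(y_i))=\prod_ip_i\cdot\Big(1+\sum_{i<j}r_{y_iy_j}\beta_i\beta_j+\tO(n^{-2})\Big),
\end{equation}
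where $p_i=\EE f_i(T_W(y_i))$, and $\beta_i=O(\tau)$ depends only on $y_i$ and $f_i$.

\emph{Close pairs are negligible.} If $y,y'$ are not aligned, then $r_{yy'}\leq0.9025$. Given that $y$ is active, $y'$ is then active with probability at most $\exp(-(0.04\tau)^2/2)$. By Lemma~\ref{lem:smooth}(b), the probability that some close, non-aligned pair is active is $O(Vn^{10}e^{-0.0008\tau^2})$. The number of active points is at most $2n^{10}$ times the size of a maximal active set without close pairs. By~\eqref{eq:product}, its eighth moment is therefore $O((n^{10}V)^8)$.

For $C_1$ large, the Cauchy--Schwarz inequality shows that tuples containing a close pair contribute $O(n^{-10})$ to each expectation below. No aligned pair occurs in them. Conversely, after using~\eqref{eq:product}, we may restore the close and repeated tuples in the sums at the same cost, because $\max p_y=\tO(e^{-0.47\tau^2})$.

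(a) By~\eqref{eq:product}, the number of points of $Y(W)$ in any fixed subset of $Y_\theta$ has variance $O(M)+\tO(M^2/n)$. Apply Chebyshev's inequality to $Y_\theta$ and to $O(1/\eps)$ sets of the form $\{\sqrt n\ip{u_y}b\leq l\}$. The expected number of points near the endpoints is $O(M/\log n)$.

(b) Let $H$ be the off-diagonal part of the Gram matrix of the $\hat y$, $y\in Y(W)$. Closed walks through at most three points contribute $\tO(M^3n^{-4})$ to $\EE\tr H^4$. By~\eqref{eq:product} and~\eqref{eq:design}, the others contribute
\[
\tr\Big(\sum_yp_y\,\hat y\otimes\hat y\Big)^4+\tO(M^4n^{-5})=\tO(M^4n^{-5}).
\]
Since $M\geq n$, we get $\|H\|_\op=\tO(Mn^{-5/4})$ with probability $1-o(1)$.

(c) Expand $\EE\sum_yF_y^2$ as a sum over $(y,x,x')$. The terms $x=x'$ give $\tO(MVn^{-2})$. For the others, use~\eqref{eq:product} with $f=\mathbf 1_{\mathcal I}$ at $y$ and $f=\varphi$ at $x,x'$. The remainder gives $\tO(MV^2n^{-4})$. Let
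\[
S_1=\sum_xp_x\hat x,\qquad S_2=\sum_xp_x\beta_x\,\hat x\otimes\hat x .
\]
The main terms are at most a constant times
\[
\sum_yp_y\Big(\ip{S_1}{\hat y}^2+\tau\,|\ip{S_1}{\hat y}\ip{S_2\hat y}{\hat y}|+\|S_2\hat y\|^2\Big),
\]
which is $\tO(MV^2n^{-4})$ by~\eqref{eq:design}. The total is $\tO(Mn^{-0.45})$, and Markov's inequality concludes.
\end{proof}

\subsection{All cosets at once.}
Let $\theta$ run over the points of type (I) in an $n^{-2}$-net of the ball of radius $2$, together with $\theta=0$. Let $b$ run over an $n^{-1}$-net of the sphere. Lemma~\ref{lem:coset} gives $\exp(O(n\log n))$ sets of matrices, each of probability at least $1/2$. By Gaussian isoperimetry~\cite{Led}, $W$ is at distance more than $2\tau\sqrt n\log n$ from a given one with probability at most $\exp(-n\log^2n)$. Hence \emph{some regular $W$ is within $\tO(\sqrt n)$ of all these sets}.

We fix such a $W$, take $A$ and $h$ from Lemma~\ref{lem:push} for $\Lambda_1=gL$, and set $\Lambda=hgL$. Then $\Lambda\cap B=\{0\}$ and (iii) holds. Since $A+A'$ is traceless, $1-o(1)\leq\det h\leq1$, which gives the covolume. Also $\|hg-I\|_\op=\tO(n^{-1/2})$, so $hg$ changes the normality constant of a set by $o(1)$ only.

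\emph{Normality.} Fix $\theta$ as above. Let $W',W''$ be matrices near $W$ in the sets attached to two directions $b',b''$. A point which belongs to only one of $Y(W')$ and $Y(W'')$ either is near an endpoint in the sense of Lemma~\ref{lem:coset}(a), or satisfies $|\ip{W'-W''}{\hat y}|\geq1/\log n$. By the Gram bounds, there are $o(M)+\tO(Kn)=o(M)$ such points. Hence $Y(W')$ is $(\eps/2+o(1))$-normal.

\emph{Proof of (i).} In case (II), compare $Y(W')$ in the same way with the set of $x\in Y_0$ such that $gx$ is a contact, using~\eqref{eq:proxy} and the Gram bound $K_0$. They differ by $o(M)+\tO(K_0n)=o(M)$ points. So the contacts give an $\eps$-normal set of unit vectors of $\Lambda$.

\emph{Proof of (ii).} Consider case (I), and let $E=W-W'+A-A_{W'}$. By Lemma~\ref{lem:lip}, $\|E\|=\tO(n^{0.56})$, and $K=\tO(n^{0.3})$. So all but $\tO(n^{1.42})+O(Mn^{-0.4})=o(M)$ points of $Y(W')$ satisfy
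\[
|\ip{W-W'}{\hat y}|\leq1,\qquad|\ip E{\hat y}|\leq1/4,\qquad|F_y|\leq1/4,
\]
where $F_y$ is computed with $W'$. Moreover, $\ip A{\widehat{gy}}=\ip A{\hat y}+\tO(n^{-0.2})$, because $\|A\|_\op\leq n^{0.3}$. For these points, \eqref{eq:h} and~\eqref{eq:proxy} give
\[
t(hgy)=T_{W'}(y)+\ip{A_{W'}}{\hat y}+\ip E{\hat y}+o(1).
\]
This lies in $[-3.6,-1.4]$, unless $y$ has a partner $x$ with $\varphi(T_{W'}(x))\neq0$.

In that case, write $g'=g_{W'}$ and $\vartheta=g'\theta_*$. Then $t(g'x)\leq1+o(1)$ and $t(g'y)\geq-3-o(1)$, so that
\[
2\ip{g'y}\vartheta-|\vartheta|^2=|g'y|^2-|g'x|^2\geq-(8+o(1))/n .
\]
Since $\sqrt n|\vartheta|\geq9$, we get $\sqrt n\ip{g'y}{\vartheta/|\vartheta|}\geq4$. By normality, this concerns at most a fraction $\Psi(-4)+\eps$ of $Y(W')$.

Let $Y'$ be the set of the remaining points. It contains more than half of $Y(W')$, and more than $V/100$ points. It has no close pair, and
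\[
\sum_{y,y'\in Y'}\ip{u_y}{u_{y'}}^2=\frac{|Y'|^2}n+\Big\|\sum_{y\in Y'}\hat y\Big\|^2\leq\frac{|Y'|^2}n+K|Y'|=(1+o(1))\frac{|Y'|^2}n .
\]
Thus $hgY'$ has the properties in (ii), with room to spare. Finally, every coset of $\Lambda$ at distance at least $10/\sqrt n$ from $\Lambda$ is the translate, by a vector of length at most $2n^{-2}$, of one of the cosets just treated. Such a translation preserves these properties.\qed

\end{document}
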